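\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\e}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}
\title{The Sharp Threshold for Disorder Chaos\\ in Diluted and L\'evy Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
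\maketitle

\begin{abstract}
Chen, Kim, and Sen \cite{CKS} proved site disorder chaos in the diluted mixed $p$-spin model on $N$ spins for perturbations of size $t\gg 1/\log N$. We show that the true threshold is $1/N$: resampling any diverging number of couplings makes the overlap vanish. This holds for every mixture, every symmetric disorder, and every positive temperature, and also for the L\'evy model with any index $\alpha\in(0,2)$. Consequently, spin glass order forces replica symmetry breaking in all of these models. We obtain the same threshold at zero temperature for the Viana--Bray model with, for example, Gaussian couplings. That model therefore has arbitrarily many nearly orthogonal configurations within \emph{bounded} energy of the ground state, and reversing a single coupling moves its ground state macroscopically with probability bounded away from zero. The proof studies branch points in the Fourier spectrum of the free energy. Correlations that survive the perturbation would force many of them, while small subgraphs of a sparse random graph have very few.
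\end{abstract}

\section{Introduction and Main Results}

A spin glass is chaotic in disorder if a slight change of the couplings makes its typical configurations nearly orthogonal to the old ones. The scaling arguments that introduced this idea \cite{BM,FH} also predict how slight the change can be. The threshold is informative, because the perturbation has to overcome the energy of a macroscopic excitation. Suppose that a fraction $t$ of the couplings is resampled in a model with order $N$ couplings. The smallest conceivable threshold is then $t\asymp1/N$, and it corresponds to macroscopic excitations of bounded energy. Krzakala--Bouchaud \cite{KB} argued that spin glasses on sparse random graphs have this threshold. Their scaling variable is $\sqrt{Nt}$, for the continuous perturbation defined below, and they tested it on ground states of random cubic graphs.

The rigorous results for diluted models are far from this scale. Chen--Panchenko \cite{CP} treated a fixed perturbation at large connectivity. Building on Chatterjee's spectral proof for the Edwards--Anderson model \cite{ChaEA}, Chen--Kim--Sen \cite{CKS} removed the restriction to large connectivity and allowed arbitrary mixtures. They also proved chaos in the L\'evy model for $1<\alpha<2$ under the continuous perturbation. For small $t$, both of their bounds have the form $CN^{-ct}$, which tends to zero only when $t\gg1/\log N$. In the diluted model, this means resampling many more than $N/\log N$ couplings.

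We prove that in both models the overlap vanishes as soon as $Nt\to\infty$. We work with the Hamiltonians as they stand: no regularizing term is added, no parameter is averaged over, and no formula for the free energy is used.

The arguments of \cite{ChaEA,CKS} rest on a parity constraint, which forces a contributing Fourier coefficient of $\la\sigma_i\sigma_j\ra$ to involve a long path. Since typical distances in a random graph are logarithmic, path length alone cannot go beyond $t\asymp 1/\log N$. We apply the parity constraint to the free energy instead, and we count branch points. The proof has three steps.
\begin{enumerate}
\item Expand the free energy in the signs of the couplings. Only subgraphs with all degrees even contribute. If $Nt\to\infty$, only those with $o(N)$ edges survive the perturbation. Such subgraphs of a sparse random graph consist almost entirely of vertices of degree two.
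\item A vertex that is weakly coupled to $D$ random spins measures their $D$-th cumulant. By the first step, no cumulant of order $D\ge4$ survives the perturbation.
\item The averaged cumulant generating function of the overlap is therefore asymptotically quadratic. It also grows at most linearly, because the overlap is bounded. Hence it is zero.
\end{enumerate}

\subsection{Diluted Mixed $p$-spin Model}

We use the setting of \cite{CKS}. Fix $\Delta\ge2$, numbers $\alpha_2,\dots,\alpha_\Delta\ge0$, and odd measurable functions $\rho_2,\dots,\rho_\Delta:\mathbb R\to\mathbb R$. Put each $p$-element subset of $[N]$ into $E_p$ independently with probability $\alpha_pN/\binom Np$, and let $E=\bigcup_pE_p$. With independent standard normal variables $J_e$ and $\sigma_e=\prod_{i\in e}\sigma_i$, the Hamiltonian is
\[
H_J(\sigma)=\sum_{p=2}^\Delta\sum_{e\in E_p}\rho_p(J_e)\sigma_e,\qquad\sigma\in\{\pm1\}^N.
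\]
Every symmetric law is the law of some $\rho_p(J)$, and we assume no moments. The Gibbs measure $G_J$ is proportional to $e^{\beta H_J}$. For $\beta=\infty$, it is uniform on the maximizers of $H_J$, which are called ground states.

\begin{definition}[Perturbations]
Let $t\ge0$ and let $J'$ be an independent copy of $J$. The \emph{continuous perturbation} is $J(t)=e^{-t}J+\sqrt{1-e^{-2t}}J'$. In the \emph{discrete perturbation}, $J_e(t)$ equals $J_e$ with probability $e^{-t}$ and $J'_e$ otherwise, independently for each $e$. Neither perturbation changes the hypergraph.
\end{definition}

The overlap is $R(\sigma,\tau)=N^{-1}\sum_i\sigma_i\tau_i$. We write $\la\cdot\ra_t$ for the average over $(\sigma,\tau)\sim G_J\otimes G_{J(t)}$, and $\la\cdot\ra$ for the average over independent samples $\sigma^1,\sigma^2,\dots$ from $G_J$. We say that the model has \emph{spin glass order} if
\begin{equation}\label{eq:order}
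\liminf_{N\to\infty}\e\la R(\sigma^1,\sigma^2)^2\ra>0.
\end{equation}

\begin{theorem}\label{thm:diluted}
Consider the diluted mixed $p$-spin model with $0<\beta<\infty$, and let $t=t_N$.
\begin{enumerate}[label=(\roman*)]
\item If $Nt\to\infty$, then for both perturbations,
\[
\lim_{N\to\infty}\e\la R(\sigma,\tau)^2\ra_t=0.
\]
\item If $Nt$ is bounded and \eqref{eq:order} holds, then for the discrete perturbation,
\[
\liminf_{N\to\infty}\e\la R(\sigma,\tau)^2\ra_t>0.
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:diluted}
\begin{enumerate}
\item By a diagonal argument, (i) can be written as
\begin{equation}\label{eq:double}
\lim_{s\to\infty}\limsup_{N\to\infty}\e\la R(\sigma,\tau)^2\ra_{s/N}=0.
\end{equation}
We do not obtain a rate in $s$. For fixed $t$, the polynomial rate of \cite[Theorem 1.5]{CKS} does not follow from our result.
\item Condition \eqref{eq:order} holds, for instance, if $\alpha_2\e\tanh^2(\beta\rho_2(J))>2\log2$. It also holds in the L\'evy model below for all large $\beta$. The appendix gives the standard argument.
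\end{enumerate}
\end{remark}

\subsection{Ground States of the Viana--Bray Model}

The case $\Delta=2$ is the Viana--Bray model \cite{VB}. Let $\cC$ be the largest component of its graph, with $\cC=\emptyset$ in case of a tie. It has linear size when $\alpha_2>1/2$. Different components can be flipped at no cost, so we also consider
\[
R_\cC(\sigma,\tau)=\frac1N\sum_{i\in\cC}\sigma_i\tau_i,\qquad d(\sigma,\tau)=\frac{|\cC|-N|R_\cC(\sigma,\tau)|}{2}.
\]
Thus $d$ is the Hamming distance on $\cC$ modulo a global flip. If the couplings have no atoms, then almost surely the ground state on each component is unique up to sign.

\begin{theorem}\label{thm:ground}
Let $\Delta=2$, $\alpha_2>1/2$, and $\beta=\infty$. Assume that the law of $\rho_2(J)$ has no atoms and has $0$ in its support.
\begin{enumerate}[label=(\roman*)]
\item If $Nt\to\infty$, then $\e\la R(\sigma,\tau)^2\ra_t\to0$ for both perturbations. For the discrete perturbation, the condition $Nt\to\infty$ is also necessary.
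\item For every $k\ge2$ and $\eps>0$, there is a constant $K$ such that for all large $N$, with probability at least $1-\eps$, there exist $\sigma^1,\dots,\sigma^k$ with
\[
H_J(\sigma^a)\ge\max H_J-K,\qquad|R(\sigma^a,\sigma^b)|\le\eps,\qquad|R_\cC(\sigma^a,\sigma^b)|\le\eps\qquad\text{for all }a\ne b.
\]
\item For $e\in E$, let $d_e$ be the distance $d$ between the ground states before and after the sign of the coupling on $e$ is reversed. There is $c>0$ such that for all large $N$,
\[
\e\,\bigl|\{e\in E:d_e\ge cN\}\bigr|\ge cN.
\]
\end{enumerate}
\end{theorem}

\subsection{L\'evy Model}

Let $0<\alpha<2$. Let $\rho$ be an odd measurable function such that $X=\rho(J)$ satisfies $\p(|X|>x)=L(x)x^{-\alpha}$, with $L$ slowly varying at infinity. Set $a_N=\inf\{x>0:\p(|X|>x)\le1/N\}$. The L\'evy model \cite{CB} has the Hamiltonian
\[
H_J(\sigma)=\frac1{a_N}\sum_{i,j=1}^N\rho(J_{ij})\sigma_i\sigma_j.
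\]

\begin{theorem}\label{thm:levy}
Both assertions of Theorem \ref{thm:diluted} hold in the L\'evy model for all $0<\alpha<2$ and $0<\beta<\infty$.
\end{theorem}

\begin{remark}
The third open problem in \cite{CKS} asks for chaos under the discrete perturbation and for $\alpha\le1$. Theorem \ref{thm:levy} answers both questions at every positive temperature.
\end{remark}

\subsection{Related Results and Applications}

A perturbation of size $s/N$ only reweights the Gibbs measure by a density of order one. The new states must therefore have been present before the perturbation, which gives the following statement about the unperturbed system.

\begin{corollary}\label{cor:rsb}
Consider the diluted mixed $p$-spin model or the L\'evy model, with $0<\beta<\infty$. For every $k\ge2$ and $\eps>0$, there is $c>0$ such that for all large $N$, with probability at least $1-\eps$,
\[
G_J^{\otimes k}\bigl(|R(\sigma^a,\sigma^b)|\le\eps\text{ for all }a\ne b\bigr)\ge c.
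\]
In particular, $0$ is in the support of every subsequential limit of the law of $|R(\sigma^1,\sigma^2)|$ under $\e\la\cdot\ra$. Under \eqref{eq:order}, no such limit is a point mass, so replica symmetry is broken.
\end{corollary}

In fully connected Gaussian models without external field, the origin is known to lie in the support of the Parisi measure \cite{AC}; see \cite{AL,Lop} for recent and much finer descriptions of the overlap. For diluted models, the M\'ezard--Parisi formula and ansatz were established recently \cite{OAI,Pan1,Pan2}. Our proofs do not use these results.

The passage from chaos to multiple valleys is due to Chatterjee \cite{ChaSK}, who found valleys with energy gap $o(N)$ in the Sherrington--Kirkpatrick model; see also \cite{CHL}. In the pure spherical $p$-spin model with $p\ge3$, Subag--Zeitouni \cite{SZ} described the critical values within bounded distance of the ground state energy. Replica calculations of the chaos scale in the Sherrington--Kirkpatrick model appear in \cite{Asp}. The response of a ground state to a single coupling has been studied numerically in \cite{SOLWN}. On $\mathbb Z^d$, Newman--Stein proved that this response cannot involve a positive density of bonds; see \cite{NS} and the references there.

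\subsection{Open Problems}
\begin{enumerate}
\item Does $\e\la R(\sigma,\tau)^2\ra_{s/N}$ converge as $N\to\infty$, and how fast does it decay in $s$?
\item Our zero temperature argument does not cover $\pm1$ couplings, hyperedges, or the L\'evy model. Is the threshold $1/N$ in these cases?
\item Find the threshold on random regular graphs, and on boxes of $\mathbb Z^d$. Our method does not apply to the lattice, where small subgraphs can have many cycles.
\end{enumerate}

\section{Preliminaries}

\subsection{Sparse Disorder}

We treat the two models together, and we will need to add a few vertices to them. Let $n=N+n_0$, where $n_0\ge0$ is fixed. An \emph{edge} is any $e\subseteq[n]$ with $2\le|e|\le\Delta$. Consider
\begin{equation}\label{eq:H}
H(\sigma)=\sum_ew_e\xi_e\sigma_e,\qquad\sigma\in\{\pm1\}^n.
\end{equation}
The weights $w_e\ge0$ and the uniform signs $\xi_e$ are all independent. The weight $w_e$ has the law of a variable $W_{N,|e|}$, which does not depend on $n_0$. Keeping only the edges inside $[N]$ therefore gives the system with $n_0=0$. The bracket $\la\cdot\ra$ always refers to this system on $[N]$. The free energy of \eqref{eq:H} is $F=\beta^{-1}\log\sum_\sigma e^{\beta H(\sigma)}$, with $F=\max H$ if $\beta=\infty$.

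\begin{assumption}\label{ass}
\leavevmode
\begin{enumerate}[label=(S\arabic*)]
\item For each $p$, the quantity $\limsup_NN^{p-1}\p(W_{N,p}>u)$ is finite for all $u>0$ and tends to $0$ as $u\to\infty$.
\item $\omega(u):=\limsup_N\sum_pN^{p-1}\e[W_{N,p}^2;W_{N,p}\le u]$ tends to $0$ as $u\downarrow0$.
\item There are $0<u_1<u_2<\infty$ with $\liminf_NN\p(u_1<W_{N,2}\le u_2)>0$.
\end{enumerate}
\end{assumption}

In the diluted model, $W_{N,p}$ equals $|\rho_p(J)|$ with probability $\alpha_pN/\binom Np=O(N^{1-p})$ and is zero otherwise. Hence (S1) and (S2) hold. So does (S3), unless $\alpha_2\p(\rho_2(J)\ne0)=0$. We handle that easier case separately.

In the L\'evy model, the diagonal terms are constants and can be dropped. Then $\Delta=2$ and $W_{N,2}=|X+X'|/a_N$, where $X'$ is an independent copy of $X$. The relation $\p(|X+X'|>x)\sim2\p(|X|>x)$ and Karamata's theorem \cite[Sections VIII.8--9]{Fel} give
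\[
N\p(W_{N,2}>u)\to2u^{-\alpha},\qquad N\e[W_{N,2}^2;W_{N,2}\le u]\to\frac{2\alpha}{2-\alpha}u^{2-\alpha}.
\]
Thus (S1)--(S3) hold for every $0<\alpha<2$.

\subsection{Fourier Expansion in the Signs}

We use the Fourier description of noise from \cite{BKS}, with the weights held fixed. A function of the signs has an expansion $f=\sum_S\hat f(S)\xi_S$, where $S$ runs over sets of edges and $\xi_S=\prod_{e\in S}\xi_e$. Define
\[
\|f\|_t^2=\sum_Se^{-t|S|}\hat f(S)^2,\qquad\partial_Tf=\sum_{S\supseteq T}\hat f(S)\xi_{S\setminus T}.
\]
The norm $\|f\|_t$ is nonincreasing in $t$, and $\|f\|_0^2=\e_\xi f^2$. The function $\partial_Tf$ is the average of $\xi_Tf$ over the signs in $T$. Obtain $\xi^t$ from $\xi$ by flipping each sign independently with probability $(1-e^{-t})/2$. Then
\begin{equation}\label{eq:noise}
\e_\xi f(\xi)g(\xi^t)=\sum_Se^{-t|S|}\hat f(S)\hat g(S),\qquad\text{so}\qquad|\e_\xi f(\xi)g(\xi^t)|\le\|f\|_t\|g\|_t.
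\end{equation}
In particular,
\[
Q_N(t):=\frac1{N^2}\sum_{i,j=1}^N\e\bigl\|\la\sigma_i\sigma_j\ra\bigr\|_t^2
\]
is the mean square overlap of the two systems with signs $\xi$ and $\xi^t$ and the same weights. The next lemma shows that it suffices to perturb the signs.

\begin{lemma}\label{lem:signs}
In both models, for both perturbations and all $0<\beta\le\infty$, we have $\e\la R(\sigma,\tau)^2\ra_t\le Q_N(t)$.
\end{lemma}

\begin{proof}
In the diluted model, condition on $E$. Regard $\phi=\la\sigma_i\sigma_j\ra$ as a function of $J$, and let $c_{\mathbf k}$ be its coefficients in the orthonormal Hermite basis. By \cite[Lemma 2.1]{CKS}, $\e\phi(J)\phi(J(t))$ equals $\sum_{\mathbf k}e^{-t|\mathbf k|}c_{\mathbf k}^2$ for the continuous perturbation and $\sum_{\mathbf k}e^{-t|\operatorname{supp}\mathbf k|}c_{\mathbf k}^2$ for the discrete one. Here $|\mathbf k|$ is the total degree, so the second sum is the larger.

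The reflection $J_e\mapsto-J_e$ reverses the coupling on $e$ and changes no other coupling. In the L\'evy model, we read $J_{\{a,b\}}$ as the pair $(J_{ab},J_{ba})$. Let $\phi_S$ be the component of $\phi$ that is odd under the reflections with $e\in S$ and even under the others. Then $|\phi_S|=|\hat\phi(S)|$. Each Hermite polynomial belongs to exactly one of these parity classes, and those in the class $S$ have $|\operatorname{supp}\mathbf k|\ge|S|$. Therefore
\[
\e\phi(J)\phi(J(t))\le\sum_Se^{-t|S|}\e\phi_S^2=\e\|\phi\|_t^2.
\]
Averaging over $i$ and $j$ completes the proof.
\end{proof}

Since $Q_N$ is nonincreasing, we may assume $t\le1$ whenever we prove that $Q_N(t)\to0$. Write $\deg_S(v)$ for the number of edges of $S$ that contain $v$. Part (i) below is the parity constraint of \cite{ChaEA} and \cite[Lemma 2.2]{CKS}.

\begin{lemma}\label{lem:parity}
Let $0<\beta\le\infty$.
\begin{enumerate}[label=(\roman*)]
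\item If $\hat F(S)\ne0$, then all degrees in $S$ are even. If $i\ne j$ and $\la\sigma_i\sigma_j\ra$ has a nonzero coefficient at $S$, then the vertices of odd degree in $S$ are exactly $i$ and $j$.
\item We have $|\partial_TF|\le w_e$ whenever $e\in T$. In particular, $\sum_{S\ni e}\hat F(S)^2\le w_e^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reversing the signs of all edges at $v$ has the same effect on $H$ as reversing $\sigma_v$. It preserves $F$, multiplies $\la\sigma_i\sigma_j\ra$ by $-1$ if $v\in\{i,j\}$ and by $1$ otherwise, and multiplies $\xi_S$ by $(-1)^{\deg_S(v)}$. This proves (i). Reversing $\xi_e$ changes $H$, and hence $F$, by at most $2w_e$. This gives the first bound in (ii), and Parseval's identity for $\partial_{\{e\}}F$ gives the second.
\end{proof}

\subsection{Branch Points in the Fourier Spectrum}

For a set $S$ of edges, let $\nu(S)$ be the number of vertices that it covers, and put
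\[
m(S)=\sum_{e\in S}(|e|-1),\qquad x(S)=m(S)-\nu(S).
\]
Let $\Gamma(u)=\{e:w_e>u\}$ and $\Gamma(u,M)=\{e:u<w_e\le M\}$. It is well known that small subgraphs of a sparse random graph have small excess $x(S)$. We need a version that does not count the very heavy edges, since the weights may have no moments.

\begin{lemma}\label{lem:sparse}
Assume (S1) and let $u>0$. There is $M>u$ with the following property. For every $\eta>0$, there is $\delta>0$ such that, with probability tending to one,
\[
x(S)\le\eta\,|S\cap\Gamma(u,M)|\qquad\text{for all }S\subseteq\Gamma(u)\text{ with }|S|\le\delta N.
\]
\end{lemma}

\begin{proof}
Take $N$ large, so that $n\le2N$. Choose $A$ with $\p(W_{N,p}>u)\le AN^{1-p}$ for all $p$. Set $K=2e^{1+\Delta(A+1)}$ and $q=(2K)^{-2\Delta}$, and choose $M>u$ with $\p(W_{N,p}>M)\le qN^{1-p}$ for all $p$. Let $h(S)=|S\cap\Gamma(M)|$. For a fixed set $S$, independence gives
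\[
\e\bigl[q^{-h(S)};S\subseteq\Gamma(u)\bigr]\le\prod_{e\in S}(A+1)N^{1-|e|}=\Bigl(\frac{\nu(S)}{N}\Bigr)^{m(S)}\prod_{e\in S}(A+1)\nu(S)^{1-|e|}.
\]
A set of $\nu$ vertices contains at most $\nu^p$ edges of size $p$. The sum of the last product over all $S$ with a given vertex set of size $\nu$ is therefore at most $e^{\Delta(A+1)\nu}$. There are at most $(2eN/\nu)^\nu$ such vertex sets. Hence, for $\nu\le m$,
\begin{equation}\label{eq:first}
\e\sum_{S\subseteq\Gamma(u):\ \nu(S)=\nu,\ m(S)=m}q^{-h(S)}\le K^\nu\Bigl(\frac\nu N\Bigr)^{m-\nu}\le K^m\Bigl(\frac mN\Bigr)^{m-\nu}.
\end{equation}

Let $\eta'=\eta/(2\Delta)$, and choose $\delta$ with $\Delta\delta\le1/2$ and $K(\Delta\delta)^{\eta'}\le1/2$. A set with $|S|\le\delta N$ has $m(S)\le\Delta|S|\le\Delta\delta N$. We exclude two kinds of such sets.

First, suppose that $x(S)\ge1$ and $h(S)\ge|S|/2$. Then $q^{h(S)}\le(2K)^{-m(S)}$. By \eqref{eq:first}, the expected number of these sets is at most $\sum_m2^{-m}\cdot2m/N$, which tends to zero.

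Second, suppose that $x(S)>\eta'm(S)$. The expected number of these sets is at most
\[
2\sum_{1\le m\le\Delta\delta N}\bigl(K(m/N)^{\eta'}\bigr)^m.
\]
Each term tends to zero and is at most $2^{-m}$, so the sum tends to zero.

Every remaining set has $x(S)\le0$ or $x(S)\le\eta'\Delta|S|\le2\eta'\Delta|S\cap\Gamma(u,M)|$.
\end{proof}

Fix $0<u_1<u_2<\infty$. Call $v$ a \emph{branch point} of $S$ if it lies in at least three edges of $S\cap\Gamma(u_1,u_2)$, and set
\[
\Br(v)=\sum_{S:\ v\text{ is a branch point of }S}e^{-t|S|}\hat F(S)^2.
\]
The scale $1/N$ enters through the next proposition.

\begin{proposition}\label{prop:branch}
Assume (S1) and (S2), and let $0<\beta\le\infty$. If $Nt\to\infty$, then $\e\min(\Br(v),1)\to0$. This expectation does not depend on $v$.
\end{proposition}

\begin{proof}
Fix $0<u<u_1$ and take $M$ from Lemma \ref{lem:sparse}. We may increase it so that $M\ge u_2$. Fix $\eta>0$, take the corresponding $\delta$, and work on the event of that lemma.

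Let $\hat F(S)\ne0$, let $b(S)$ be the number of branch points of $S$, and put $S'=S\cap\Gamma(u)$. Since $|e|\le2(|e|-1)$,
\[
\sum_{v:\,\deg_{S'}(v)\ge1}(\deg_{S'}(v)-2)=\sum_{e\in S'}|e|-2\nu(S')\le2x(S').
\]
Each branch point contributes at least $1$ to the left side. The only negative terms come from vertices of degree one in $S'$. By Lemma \ref{lem:parity}(i), each of these lies in an edge of $S\setminus\Gamma(u)$. Thus, if $|S|\le\delta N$,
\[
b(S)\le2\eta\,|S\cap\Gamma(u,M)|+\Delta\,|S\setminus\Gamma(u)|.
\]
If $|S|>\delta N$, we use $b(S)\le\Delta|S\cap\Gamma(u,M)|$ and $e^{-t|S|}\le e^{-\delta Nt}$. In both cases,
\[
e^{-t|S|}b(S)\le\bigl(2\eta+\Delta e^{-\delta Nt}\bigr)|S\cap\Gamma(u,M)|+\Delta\,|S\setminus\Gamma(u)|.
\]
Multiply by $\hat F(S)^2$ and sum over $S$. Lemma \ref{lem:parity}(ii) gives
\[
\sum_{v\in[n]}\Br(v)\le\bigl(2\eta+\Delta e^{-\delta Nt}\bigr)M^2|\Gamma(u)|+\Delta\sum_{e:\,w_e\le u}w_e^2.
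\]
By (S1), $\e|\Gamma(u)|\le C_uN$ for large $N$. The vertices are exchangeable, and the event of Lemma \ref{lem:sparse} has probability tending to one. Hence
\[
\limsup_{N\to\infty}\e\min(\Br(v),1)\le2\eta M^2C_u+\Delta\,\omega(u).
\]
Since $M$ does not depend on $\eta$, we can let $\eta\downarrow0$ and then $u\downarrow0$.
\end{proof}

\subsection{Attaching a Spider}\label{sec:spider}

We now turn Proposition \ref{prop:branch} into a statement about $D$ given spins. Fix $D\ge3$ and $k\ge1$. A \emph{spider} centered at $o$ is a union of $D$ paths, called legs, that start at $o$ and are otherwise disjoint. Each leg consists of $k$ edges of size two. The far ends of the legs are the \emph{feet}, and the other vertices form the \emph{body}.

Take $u_1,u_2$ as in (S3), and fix $0<u<u_1$. In the diluted model, we also allow $u=0$. A spider is \emph{exposed} if its edges belong to $\Gamma(u_1,u_2)$ and every other edge meeting its body has weight at most $u$.

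Let $n_0=1+D(k-1)$. Fix a spider $T$ with center $o$, body $[n]\setminus[N]$, and feet $1,\dots,D$. Let $\cA$ be the event that $T$ is exposed. This event is independent of all the signs and of the system on $[N]$.

\begin{lemma}\label{lem:spider}
Assume (S1)--(S3), and let $0<\beta\le\infty$. If $t\le1$ and $Nt\to\infty$, then
\[
\e\bigl[\|\partial_TF\|_t\bigm|\cA\bigr]\to0.
\]
\end{lemma}

\begin{proof}
At most $n_0n^{p-1}$ edges of size $p$ meet the body, and each has weight above $u$ with probability $O(N^{1-p})$. Together with (S3), this gives $\p(\cA)\ge cN^{-Dk}$ for large $N$.

There are $(n-1)(n-2)\cdots(n-Dk)/D!$ spiders centered at $o$. At most one of them is exposed, because an exposed spider is recovered by following the edges of $\Gamma(u)$ from $o$ for $k$ steps. Invariance under the permutations of $[n]$ that fix $o$ now gives
\[
\e\min(\Br(o),1)\ge\frac{(n-1)\cdots(n-Dk)}{D!}\,\p(\cA)\,\e\bigl[\min(\Br(o),1)\bigm|\cA\bigr].
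\]
The factor in front of the conditional expectation is bounded away from zero. By Proposition \ref{prop:branch}, $\Br(o)\to0$ in probability conditionally on $\cA$. On $\cA$, the center is a branch point of every $S\supseteq T$, so $\|\partial_TF\|_t^2\le e^{Dk}\Br(o)$. Also $\|\partial_TF\|_t\le u_2$ by Lemma \ref{lem:parity}(ii). The claim follows by bounded convergence.
\end{proof}

\section{Proofs of Theorems \ref{thm:diluted} and \ref{thm:levy}}

In this section, $0<\beta<\infty$. For $i_1,\dots,i_D\in[N]$, define
\[
U_D(i_1,\dots,i_D)=\frac{\partial^D}{\partial x_1\cdots\partial x_D}\log\Bigl\la\cosh\sum_{l=1}^Dx_l\sigma_{i_l}\Bigr\ra\Big|_{x=0}.
\]
This is the joint cumulant of $\sigma_o\sigma_{i_1},\dots,\sigma_o\sigma_{i_D}$, where $\sigma_o$ is an independent uniform sign. The extra sign lets us treat Gibbs measures without spin flip symmetry. These cumulants are bounded by a constant depending only on $D$. We abbreviate $U_D=U_D(1,\dots,D)$.

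\subsection{Vanishing of the Higher Cumulants}

\begin{proposition}\label{prop:cumulant}
Assume (S1)--(S3). If $t\le1$ and $Nt\to\infty$, then $\e\|U_D\|_t\to0$ for every even $D\ge4$.
\end{proposition}

\begin{proof}
Put $r_1=\tanh(\beta u_1)$ and $r_2=\tanh(\beta u_2)$. Fix $k$ with $r_2^k\le1/2$, fix $0<u<u_1$, and work on the event $\cA$ of Section \ref{sec:spider}. Call an edge \emph{extra} if it meets the body of $T$ and is not in $T$. Let $F^\circ$ and $\la\cdot\ra^\circ$ be the free energy and Gibbs average after the extra edges are removed.

\smallskip
\noindent\textbf{Step 1: Removing the extra edges.} Let $Y=\sum w_e\xi_e\sigma_e$ and $\Sigma=\sum w_e^2$, with both sums over the extra edges. Then $F-F^\circ=\beta^{-1}\log\la e^{\beta Y}\ra^\circ$. Condition on everything except the signs of the extra edges. Jensen's inequality, applied once to $\la\cdot\ra^\circ$ and once to these signs, shows that the conditional mean of $F-F^\circ$ lies in $[0,\beta\Sigma/2]$. The conditional variance is at most $\Sigma$, since $|\partial_{\{e\}}F|\le w_e$. Consequently,
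\begin{equation}\label{eq:extra}
\|\partial_T(F-F^\circ)\|_t\le\|F-F^\circ\|_0\le\sqrt\Sigma+\frac{\beta\Sigma}2.
\end{equation}
Given $\cA$, each extra weight is conditioned on the event $\{w_e\le u\}$, whose probability tends to one. Hence $\limsup_N\e[\Sigma\mid\cA]\le n_0\,\omega(u)$.

\smallskip
\noindent\textbf{Step 2: Summing over the body.} For the leg with foot $l$, let $\theta_l=\prod\tanh(\beta w_e)$ and $\zeta_l=\prod\xi_e$, with products over that leg. Then $r_1^k\le\theta_l\le r_2^k$. Write $e^{\beta w_e\xi_e\sigma_e}=\cosh(\beta w_e)(1+\tanh(\beta w_e)\xi_e\sigma_e)$ for $e\in T$ and sum over the spins in the body. Up to a term that does not depend on the signs in $T$, we find that $\beta F^\circ$ equals $\Psi(\theta_1\zeta_1,\dots,\theta_D\zeta_D)$, where
\[
\Psi(y)=\log\Bigl\la\frac12\sum_{\sigma_o=\pm1}\prod_{l=1}^D(1+y_l\sigma_o\sigma_l)\Bigr\ra.
\]
Since $\xi_T=\zeta_1\cdots\zeta_D$,
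\[
\beta\,\partial_TF^\circ=2^{-D}\sum_{\zeta\in\{\pm1\}^D}\zeta_1\cdots\zeta_D\,\Psi(\theta_1\zeta_1,\dots,\theta_D\zeta_D)=2^{-D}\int_{\prod_l[-\theta_l,\theta_l]}\frac{\partial^D\Psi}{\partial y_1\cdots\partial y_D}\,dy.
\]
The substitution $y_l=\tanh x_l$ turns $\Psi$ into $\log\la\cosh\sum_lx_l\sigma_l\ra-\sum_l\log\cosh x_l$. The integrand therefore equals $U_D$ at $y=0$. On $[-1/2,1/2]^D$, the function $e^\Psi$ is a multilinear polynomial with coefficients in $[-1,1]$, and it is at least $2^{-D}$. So the derivatives of $\Psi$ of order $D+1$ are bounded there by a constant depending only on $D$. It follows that
\begin{equation}\label{eq:taylor}
\Bigl|\frac{\beta\,\partial_TF^\circ}{\theta_1\cdots\theta_D}-U_D\Bigr|\le C_D\,r_2^k.
\end{equation}

\smallskip
\noindent\textbf{Step 3: Taking limits.} By \eqref{eq:extra} and \eqref{eq:taylor}, on $\cA$,
\[
\|U_D\|_t\le C_D\,r_2^k+\beta r_1^{-Dk}\Bigl(\|\partial_TF\|_t+\sqrt\Sigma+\frac{\beta\Sigma}2\Bigr).
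\]
The left side is independent of $\cA$. Taking conditional expectations and using Lemma \ref{lem:spider}, we get
\[
\limsup_{N\to\infty}\e\|U_D\|_t\le C_D\,r_2^k+\beta r_1^{-Dk}\Bigl(\sqrt{n_0\,\omega(u)}+\frac{\beta n_0\,\omega(u)}2\Bigr).
\]
The left side depends on neither $u$ nor $k$. Let $u\downarrow0$ and then $k\to\infty$.
\end{proof}

\subsection{Chaos above the Threshold}

The next step is a version of the classical fact that a bounded random variable whose higher cumulants all vanish is constant.

\begin{proposition}\label{prop:second}
If $\e\|U_D\|_t\to0$ for every even $D\ge4$, then $Q_N(t)\to0$.
\end{proposition}

\begin{proof}
Sample $\tau$ from the Gibbs measure with signs $\xi^t$, and let $\la\cdot\ra$ average over $\sigma$ in the system with signs $\xi$. On the strip $|\operatorname{Im}z|<1$, define
\[
\Lambda_N(z)=\e\log\bigl\la\cosh\bigl(zR(\sigma,\tau)\bigr)\bigr\ra,
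\]
where $\e$ includes the average over $\tau$. For $|r|\le1$ and $z$ in the strip, we have $\operatorname{Re}\cosh(zr)\ge\cos1$ and $|\cosh(zr)|\le e^{|\operatorname{Re}z|}$. With the principal logarithm, the expression under $\e$ is therefore analytic and bounded in modulus by $|\operatorname{Re}z|+3$. Thus $\Lambda_N$ is analytic, it can be differentiated under $\e$, and
\begin{equation}\label{eq:linear}
|\Lambda_N(z)|\le|\operatorname{Re}z|+3.
\end{equation}
Moreover, $\Lambda_N$ is even, $\Lambda_N(0)=0$, and $\Lambda_N''(0)=Q_N(t)$.

By multilinearity of cumulants,
\[
\Lambda_N^{(D)}(0)=\frac1{N^D}\sum_{i_1,\dots,i_D}\e\bigl[\tau_{i_1}\cdots\tau_{i_D}\,U_D(i_1,\dots,i_D)\bigr].
\]
The Gibbs average of $\tau_{i_1}\cdots\tau_{i_D}$ is a function of the weights and of $\xi^t$ that is bounded by one. By \eqref{eq:noise} and exchangeability, each term with distinct indices is at most $\e\|U_D\|_t$ in modulus. The other terms contribute $O(1/N)$ in total. Hence $\Lambda_N^{(D)}(0)\to0$ for every even $D\ge4$.

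By \eqref{eq:linear} and Montel's theorem, every subsequence of $(\Lambda_N)$ has a further subsequence that converges locally uniformly on the strip, together with all derivatives. All Taylor coefficients of the limit at $0$ vanish, except possibly the second. The limit is therefore $cz^2$ on the whole strip. Letting $z\to\infty$ along the real axis in \eqref{eq:linear} shows that $c=0$. Thus $Q_N(t)=\Lambda_N''(0)\to0$.
\end{proof}

\begin{proof}[\bf Proof of part (i) in Theorems \ref{thm:diluted} and \ref{thm:levy}]
If (S3) holds, combine Lemma \ref{lem:signs} with Propositions \ref{prop:cumulant} and \ref{prop:second}.

The remaining case is a diluted model with no nonzero two-spin couplings, so we may discard $E_2$. Suppose that $i\ne j$ and that $\la\sigma_i\sigma_j\ra$ has a nonzero coefficient at $S$. Then $S\subseteq E$, and all its edges have size at least three. Lemma \ref{lem:parity}(i) gives
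\[
2\nu(S)-2\le\sum_{e\in S}|e|\le\frac32m(S),\qquad\text{so}\qquad x(S)\ge\frac{m(S)}4-1.
\]
In particular, the integer $x(S)$ is nonnegative. Apply Lemma \ref{lem:sparse} to the weights $\1_{\{e\in E\}}$, with $u=1/2$ and $\eta=1/4$. With probability tending to one, every such $S$ with $|S|\le\delta N$ has $x(S)\le|S|/4\le m(S)/8$, and hence $\nu(S)\le m(S)\le8$. By \eqref{eq:first}, the expected number of these sets is bounded. Each of them determines the pair $\{i,j\}$. For all other pairs, $\|\la\sigma_i\sigma_j\ra\|_t^2\le e^{-\delta Nt}$. Hence $Q_N(t)\le e^{-\delta Nt}+o(1)$, and Lemma \ref{lem:signs} finishes the proof.
\end{proof}

\subsection{Perturbations of Order $1/N$}

\begin{lemma}\label{lem:density}
Consider either model under the discrete perturbation. If $Nt$ is bounded, then the random variables $\chi=\sum_\sigma G_{J(t)}(\sigma)^2/G_J(\sigma)$ are tight as $N\to\infty$.
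\end{lemma}

\begin{proof}
Write $H_J=H^\circ+Y$ and $H_{J(t)}=H^\circ+Y'$, where $H^\circ$ collects the terms that are not resampled. Let $\Sigma$ be the sum of the squares of all the coefficients in $Y$ and $Y'$. In the L\'evy model, these are the individual coefficients $\rho(J_{ij})/a_N$, which also satisfy (S1) and (S2).

Each term is resampled with probability $O(1/N)$. By (S1), for large $N$, the probability that some coefficient of $Y$ or $Y'$ exceeds $M$ in modulus is small when $M$ is large. By (S1) and (S2), the expected sum of the squares of the other coefficients is bounded in $N$. Hence $\Sigma$ is tight.

Let $\la\cdot\ra^\circ$ be the Gibbs average for $H^\circ$. Given $H^\circ$ and the moduli of the coefficients in $Y$ and $Y'$, their signs are independent and uniform. For $|a|,|a'|\le2\beta$, the conditional mean of $\la e^{aY+a'Y'}\ra^\circ$ is therefore at most $e^{2\beta^2\Sigma}$, so this average is tight. Finally, Jensen's inequality gives
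\[
\chi=\frac{\la e^{\beta Y}\ra^\circ\la e^{2\beta Y'-\beta Y}\ra^\circ}{(\la e^{\beta Y'}\ra^\circ)^2}\le\la e^{\beta Y}\ra^\circ\la e^{2\beta Y'-\beta Y}\ra^\circ\la e^{-2\beta Y'}\ra^\circ.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of part (ii) in Theorems \ref{thm:diluted} and \ref{thm:levy}]
The pair $(J,J(t))$ is exchangeable, so $\chi'=\sum_\sigma G_J(\sigma)^2/G_{J(t)}(\sigma)$ is also tight. By the Cauchy--Schwarz inequality and $|R|\le1$,
\[
\la R(\sigma^1,\sigma^2)^2\ra^2\le\chi'\,\la R(\sigma,\tau)^2\ra_t.
\]
If $\e\la R(\sigma,\tau)^2\ra_t\to0$ along a subsequence, then $\la R(\sigma^1,\sigma^2)^2\ra\to0$ in probability along that subsequence. This contradicts \eqref{eq:order}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:rsb}]
Let $J^1,\dots,J^k$ be discrete perturbations of $J$ with $t=s/N$, conditionally independent given $J$. For $a\ne b$, the pair $(J^a,J^b)$ has the law of $(J,J(2t))$. Let $\mathcal O$ be the set of $k$-tuples of configurations whose pairwise overlaps are at most $\eps$ in modulus. By \eqref{eq:double} and Markov's inequality, we can choose $s$ so that, for large $N$,
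\[
(G_{J^1}\otimes\dots\otimes G_{J^k})(\mathcal O)\ge\frac12
\]
with probability at least $1-\eps/2$. By the Cauchy--Schwarz inequality, the square of the left side is at most $\chi_1\cdots\chi_k\,G_J^{\otimes k}(\mathcal O)$, where each $\chi_a$ has the law of $\chi$. Lemma \ref{lem:density} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:ground}}

At zero temperature, long legs no longer weaken the interaction. We use four single edges of small weight instead, and we first show that they rarely disturb the ground state.

The graph is an Erd\H os--R\'enyi graph with mean degree $2\alpha_2>1$. Thus $|\cC|/N\to\gamma$ in probability for some $\gamma>0$, and the second largest component has $O(\log N)$ vertices with probability tending to one. We also use the stability of the giant component \cite[Theorem 3.9]{BJR}: for every $\eta>0$, there is $\delta>0$ such that, with probability tending to one, every graph obtained by deleting at most $\delta N$ edges has a component with at least $(\gamma-\eta)N$ vertices.

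For $e\in E$, let $M_e^\pm$ be the maximum of $H_J$ over the configurations with $\sigma_e=\pm1$. Call $e$ \emph{$r$-soft} if $|M_e^+-M_e^-|\le r$. This difference is, up to normalization, the flexibility of Newman--Stein; see \cite{NS}. Let $\cB_r$ be the event that the vertices $1,2,3,4$ lie in $\cC$, but do not lie in one component after the $r$-soft edges are deleted.

\begin{lemma}\label{lem:soft}
We have $\lim_{r\downarrow0}\limsup_N\p(\cB_r)=0$.
\end{lemma}

\begin{proof}
Given the graph, $M_e^+-M_e^-$ is the sum of $2\rho_2(J_e)$ and a variable independent of $J_e$. Hence each edge is $r$-soft with probability at most
\[
\psi(r)=\sup_y\p(|2\rho_2(J)-y|\le r).
\]
Since there are no atoms, $\psi(r)\to0$ as $r\downarrow0$. Fix $0<\eta<\gamma$ and take $\delta$ from the stability theorem. Since $\e|E|=\alpha_2N$, there are more than $\delta N$ soft edges with probability at most $\alpha_2\psi(r)/\delta$. Otherwise, outside an event of probability $o(1)$, all but at most $2\eta N$ vertices of $\cC$ remain in one component. By exchangeability,
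\[
\limsup_{N\to\infty}\p(\cB_r)\le8\eta+\frac{\alpha_2\psi(r)}\delta.
\]
Let $r\downarrow0$ and then $\eta\downarrow0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:ground}]
\textbf{(i)} Assume $t\le1$ and $Nt\to\infty$. Let $\sigma^*$ and $\tau^*$ be ground states for the signs $\xi$ and $\xi^t$. Let $I$ be the indicator of $\{1,2,3,4\}\subseteq\cC$, and set $\Phi=I\sigma_1^*\sigma_2^*\sigma_3^*\sigma_4^*$. This does not depend on the choice of $\sigma^*$. Spins in different components are uncorrelated, and the small components contain a vanishing fraction of all pairs. Using \eqref{eq:noise} and exchangeability, we obtain
\begin{equation}\label{eq:four}
Q_N(t)=\e R_\cC(\sigma^*,\tau^*)^2+o(1),\qquad\e R_\cC(\sigma^*,\tau^*)^4=\e\|\Phi\|_t^2+O(1/N).
\end{equation}
Since $\|\Phi\|_t\le1$, it suffices by Lemma \ref{lem:signs} to prove that $\e\|\Phi\|_t\to0$.

The law of $\rho_2(J)$ has $0$ in its support and has no atom there. So (S3) holds with $u_2=9u_1/8$ for arbitrarily small values of $u_1$. Fix one, and use Section \ref{sec:spider} with $D=4$, $k=1$, and $u=0$. On $\cA$, writing $w_l\xi_l$ for the coupling on $\{o,l\}$, we have
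\[
F=\max_{\sigma\in\{\pm1\}^N}\Bigl(H_J(\sigma)+\Bigl|\sum_{l=1}^4w_l\xi_l\sigma_l\Bigr|\Bigr).
\]
Put $r=4u_2$. Any maximizer has $H_J(\sigma)\ge\max H_J-r$, so it satisfies $\sigma_e=\sigma_e^*$ on every edge that is not $r$-soft. If $I=1$ and $\cB_r$ fails, it therefore agrees with $\sigma^*$ on $\{1,2,3,4\}$ up to a common sign. In this case $F=\max H_J+|\sum_lw_l\xi_l\sigma_l^*|$, and hence
\[
\partial_TF=c(w)\,\Phi,\qquad\text{where}\quad c(w)=\e_\xi\Bigl[\xi_1\xi_2\xi_3\xi_4\Bigl|\sum_{l=1}^4w_l\xi_l\Bigr|\Bigr].
\]
If all four weights equal $u_1$, then $c(w)=u_1(2\cdot4-8\cdot2)/16=-u_1/2$. Moving them within $[u_1,u_2]$ changes $c(w)$ by at most $(\sum_l(w_l-u_1)^2)^{1/2}\le u_1/4$. Thus $|c(w)|\ge u_1/4$. Since $|\partial_TF|\le u_2$ throughout $\cA$, we conclude that on $\cA$,
\[
\Bigl|\Phi-\frac{I\,\partial_TF}{c(w)}\Bigr|\le6\cdot\1_{\cB_r}.
\]
Here $I$ and $c(w)$ do not depend on the signs, and $\Phi$ and $\cB_r$ are independent of $\cA$. Therefore
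\[
\e\|\Phi\|_t\le\frac4{u_1}\e\bigl[\|\partial_TF\|_t\bigm|\cA\bigr]+6\,\p(\cB_r)^{1/2}.
\]
Let $N\to\infty$ and apply Lemma \ref{lem:spider}. Then let $u_1\downarrow0$ and apply Lemma \ref{lem:soft}. This proves chaos.

Conversely, given $E$, the discrete perturbation resamples no edge with probability $e^{-t|E|}$. Hence
\[
\e\la R(\sigma,\tau)^2\ra_t\ge\e\bigl[e^{-t|E|}(|\cC|/N)^2\bigr],
\]
which stays bounded away from zero along any subsequence on which $Nt$ is bounded.

\smallskip
\noindent\textbf{(ii)} Take $J^1,\dots,J^k$ as in the proof of Corollary \ref{cor:rsb}, and independently sample a uniform ground state $\sigma^a$ of each $H_{J^a}$. The components receive independent signs, so $\e R_\cC(\sigma^a,\sigma^b)^2\le\e R(\sigma^a,\sigma^b)^2$ for $a\ne b$. By (i) and Markov's inequality, we can choose $s$ so that, for large $N$, all the required overlap bounds hold with probability at least $1-\eps/2$. Since $\sigma^a$ maximizes $H_{J^a}$,
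\[
\max H_J-H_J(\sigma^a)\le2\sum_{e\in E}\bigl|\rho_2(J_e)-\rho_2(J_e^a)\bigr|.
\]
The expected number of resampled edges is at most $\alpha_2s$, and each contributes a term whose law does not depend on $N$. The right side is therefore tight, which gives $K$.

\smallskip
\noindent\textbf{(iii)} The proof of (i) shows that $\e|R_\cC(\sigma^*,\tau^*)|\to0$ whenever $Nt\to\infty$. Hence there is $s$ such that $\e\,d(\sigma^*,\tau^*)\ge\gamma N/4$ for $t=s/N$ and all large $N$. Pass from $\xi$ to $\xi^t$ one edge at a time. At each step the current signs are uniform, and the next sign is flipped independently with probability at most $t/2$. The triangle inequality for $d$ gives
\[
\frac{\gamma N}4\le\frac s{2N}\,\e\sum_{e\in E}d_e\le\frac s{2}\Bigl(c\,\alpha_2N+\e\,\bigl|\{e\in E:d_e\ge cN\}\bigr|\Bigr)
\]
for every $c>0$. The choice $c=\gamma/(2s(1+\alpha_2))$ proves the claim.
\end{proof}

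\appendix
\section{Proof of item 2 in Remark \ref{rem:diluted}}

Use the notation \eqref{eq:H} with $n_0=0$. For $|e|=2$, let $\theta_e=\tanh(\beta w_e\xi_e)$, and let $\mu_e$ be the value of $\la\sigma_e\ra$ when the coupling on $e$ is set to zero. Then $\mu_e$ is independent of $\theta_e$, and $\la\sigma_e\ra=(\theta_e+\mu_e)/(1+\theta_e\mu_e)$. Averaging over $\xi_e$ gives
\[
\e\,\theta_e\la\sigma_e\ra=\e\,\frac{\theta_e^2(1-\mu_e^2)}{1-\theta_e^2\mu_e^2}\ge\e\theta_e^2\,\bigl(1-\e\mu_e^2\bigr).
\]
Put $\kappa_N=\frac{N-1}2\e\theta_e^2$. Summing over the pairs and using the maximal inequality for $2^N$ sub-Gaussian variables, we get
\[
N\kappa_N\bigl(1-\e\mu_e^2\bigr)\le\e\max_\sigma\sum_{|e|=2}\theta_e\sigma_e\le N\sqrt{2\kappa_N\log2}.
\]
Since $w_e\to0$ in probability, $\e\mu_e^2=\e\la R(\sigma^1,\sigma^2)^2\ra+o(1)$. Thus \eqref{eq:order} holds whenever $\liminf_N\kappa_N>2\log2$. In the diluted model, $\kappa_N=\alpha_2\e\tanh^2(\beta\rho_2(J))$. In the L\'evy model, the weights above $1/\beta$ already give $\liminf_N\kappa_N\ge\beta^\alpha\tanh^2(1)$. \qed

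\end{document}
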